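# Constant-factor LP rounding for multistage $k$-median and stochastic $k$-server in every metric space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that any sequence of fractional placements of $k$ servers in a finite metric space can be rounded to a sequence of placements of exactly $k$ servers. The rounding loses only an absolute constant factor in total movement and in the distance distribution of every point at every stage. This gives the first constant-factor approximations for multistage $k$-median and $k$-means with movement costs, on general metrics and with any number of stages. It also gives a constant-factor approximation to the optimal online policy for stochastic $k$-server with independent, non-identical requests. The previous bound was $O(\log n)$, and a constant was posed as an open problem by Deng, Li and Rabani. The main tool is a dimension-free inequality for the nearest-neighbour distances of moving points.

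## 1. Introduction

In multistage optimization [10, 14], one solves a sequence of instances and pays for changing the solution. Bampis, Escoffier and Kononov [3] ask to what extent LP methods work in this setting. Their two-threshold scheme handles covering and prize-collecting problems, and An, Norouzi-Fard and Svensson [2] handle dynamic facility location. In these problems one can buy a constant factor more than the LP does. We treat metric clustering, where the budget of $k$ centers must be met exactly.

Let $(X,d)$ be a metric space with $n$ points. Write $B(v,r)$ for the closed ball and $a^+=\max(a,0)$. A *configuration* is a vector $y\in\mathbb R_{\ge0}^X$ of total mass $k$, where $k$ is a positive integer. A *schedule* is a sequence $y=(y^1,\dots,y^T)$ of configurations. Its movement is
$$\operatorname{mov}(y)=\sum_{t=2}^T W(y^{t-1},y^t),$$
where $W$ is the earthmover distance. An integral configuration $S$ is a multiset of $k$ servers, and $d(v,S)$ is the distance from $v$ to the nearest one.

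*Multistage $k$-median*, also called dynamic $k$-median or facility reallocation, asks for an integral schedule minimizing
$$\gamma\operatorname{mov}(S)+\sum_{t,v}w_t(v)\,d(v,S^t),$$
for given nonnegative $\gamma$ and $w_t(v)$.

In *stochastic $k$-server*, request $t$ is drawn independently from a known distribution $\pi_t$, and a server must move to it. The goal is to approximate the expected movement of the best online policy.

### Previous results

* Dehghani, Ehsani, Hajiaghayi, Liaghat and Seddighin [8] reduced stochastic $k$-server to multistage $k$-median, losing a factor 3. Using tree embeddings they obtained an $O(\log n)$-approximation on general metrics.
* Multistage $k$-median is solvable exactly on the line [8, 11].
* Constant factors are known for one stage with a prescribed start [1, 12] and for two stages [9].
* Deng, Li and Rabani [9] gave an $O(\gamma/\varepsilon)$-approximation for constant $T\ge3$ when all weights are at least $\varepsilon$. Their results cover ordered objectives. They state a constant approximation for stochastic $k$-server as an open problem.
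* With identically distributed requests, a static $k$-median solution suffices (Cogill and Lall; see [6]).
* Coester, Huang and Mitzenmacher [7] reduce the adversarial online version to $k$-server. With OpenAI's announced $k$-server bound, this gives competitive ratio $O(\log^2k)$. No constant is possible in that model.

### New results

**Theorem 1 (rounding).** There are an absolute constant $C$ and a randomized algorithm, polynomial in $k$ and the input size, that turn any rational schedule $y$ into an integral schedule $S$ such that:

(a) $\mathbb E\operatorname{mov}(S)\le C\operatorname{mov}(y)$;

(b) $\mathbb E\,S^t(x)\le C\,y^t(x)$ for all $t,x$;

(c) $\Pr[d(v,S^t)>Cr]\le20\,\bigl(1-y^t(B(v,r))\bigr)^+$ for all $t,v$ and $r\ge0$.

The algorithm does not see the clients or the objective. It uses no extra servers, and there is no additive error.

**Theorem 2 (applications).** On every finite metric, the following problems have randomized polynomial-time $O(1)$-approximations. The constants are independent of $n,k,T,\gamma$ and the weights.

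1. Multistage $k$-median, $k$-means and their prize-collecting versions, with any number of stages. Stage-dependent opening costs, stage-dependent sets of allowed locations and a prescribed initial configuration may be included. The natural LP has constant integrality gap.
2. Stochastic $k$-server with arbitrary independent request distributions.
3. The dynamic ordered $k$-median problem of [9], for every fixed $T$, with no assumption on the weights.

These ratios are optimal up to the value of the constant, since static $k$-median is APX-hard. Our constant is very large, and we have not tried to optimize it.

### Method

As in static $k$-median rounding [5], we consolidate mass into heavy points and pass through a half-integral solution. As in [9], we use integrality of network flows. We create and destroy clusters at two different thresholds, following the idea of [3].

The difficulty is to pay for rebuilding clusters. One moving piece of mass can disturb clusters at many distance scales at once, so charging each scale separately loses a factor equal to the number of scales. Section 2 proves an inequality that avoids this loss. Section 3 uses it to consolidate a schedule. Sections 4 and 5 prove the two theorems.

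All $O(\cdot)$ constants are absolute.

## 2. A nearest-neighbour inequality

Let $\Omega$ be a finite set of *particles*, each with a trajectory $p_1(\omega),\dots,p_T(\omega)$ in $X$. An *interval family* is a set of pairs $(\omega,[s,t])$, with integers $1\le s<t\le T$, in which the intervals of any one particle have disjoint interiors. Fix
$$\Lambda=3^{11}.$$

**Theorem 3.** Suppose $|\Omega|\ge2$ and the trajectories have total length $L$. Let $\nu_t(\omega)=\min_{\omega'\ne\omega}d(p_t(\omega),p_t(\omega'))$. Every interval family satisfies
$$\sum_{(\omega,[s,t])}\bigl(\nu_s(\omega)-\Lambda\nu_t(\omega)\bigr)^+\le210\,\Lambda L .$$

*Proof.* Embed $X$ isometrically in $\ell_\infty^n$ and interpolate the trajectories linearly, so that time ranges over the real interval $[1,T]$. We will view the trajectories as a forest and shorten it at each scale in turn.

**Step 1: separated scales.** Let $f(u)$ count the pairs in the family with $\nu_t(\omega)\le u\le\nu_s(\omega)/\Lambda$. The sum to be bounded equals $\Lambda\int_0^\infty f(u)\,du$.

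Put $\Gamma=10\Lambda$. We will show that for every $u_0>0$ and every $J$, with $u_j=u_0\Gamma^j$,
$$\sum_{j=0}^Ju_jf(u_j)\le14L.\tag{1}$$
This suffices, because then
$$\int_0^\infty f(u)\,du=\int_1^\Gamma\sum_{j\in\mathbb Z}u\Gamma^jf(u\Gamma^j)\,\frac{du}u\le14L\ln\Gamma\le210L .$$

**Step 2: events.** For each pair counted by $f(u_j)$, pass to a subinterval $[s,t]$ such that
$$\nu_s(\omega)=\Lambda u_j,\qquad\nu_t(\omega)=u_j,\qquad u_j\le\nu_\tau(\omega)\le\Lambda u_j\quad(s\le\tau\le t).$$
For a fixed particle these subintervals are pairwise disjoint, even over different $j$, since $\Gamma>\Lambda$. Hence those on which $\omega$ travels at least $u_j/10$ contribute at most $10L$ to (1).

Call the others *events of level $j$*, and let $E_j$ be their number. Put $E_{>j}=\sum_{i>j}E_i$. It remains to prove $\sum_ju_jE_j\le4L$.

For an event $e=(\omega,[s,t])$ of level $j$, put $a_e=p_s(\omega)$ and define the cylinder
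$$Z_e=\{z:\|z-a_e\|\le3^{10}u_j\}\times[s,t].$$
Cylinders of the same level are disjoint. Indeed, if $e'$ starts during $e$, then its particle is at that moment at distance at least $\Lambda u_j$ from the particle of $e$. So $\|a_e-a_{e'}\|\ge(\Lambda-0.1)u_j>2\cdot3^{10}u_j$.

The event has two *terminals* in space-time: $w_e=(a_e,s)$ and $x_e=(p_t(\omega'),t)$, where $\omega'$ is a nearest neighbour of $\omega$ at time $t$.

**Step 3: forests.** A *space-time forest* is a finite rooted forest whose vertices are labelled by pairs (position, time). Roots have time 1, and time does not decrease from parent to child. Labels may repeat. Edges are straight segments and may be subdivided. The length of an edge is the distance between the positions of its ends, and $|F|$ is the total length of a forest $F$.

Call $F$ *$j$-valid* if:

* it has a designated vertex for each terminal of each event of level at least $j$; and
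* for every point $(z,\tau)$ of $F$, some particle is within $u_j/10$ of $z$ at time $\tau$.

The disjoint union of the trajectories is a $0$-valid forest $F_0$ of length $L$. From a $j$-valid forest $F_j$ we will construct a $(j+1)$-valid forest $F_{j+1}$ with
$$u_jE_j\le3\bigl(|F_j|-|F_{j+1}|\bigr)+u_jE_{>j}.\tag{2}$$
Summing (2) gives $\sum u_jE_j\le3L+\frac1{\Gamma-1}\sum u_jE_j$, and hence $\sum u_jE_j\le4L$.

**Step 4: shortening the forest.** If $E_j\le E_{>j}$, take $F_{j+1}=F_j$.

Otherwise, repeatedly delete childless vertices that are not terminals of level at least $j$. Then *mark* these terminals and all vertices with at least two children. Every leaf is a terminal, so there are at most $4(E_j+E_{>j})\le8E_j$ marked vertices. The cylinders are disjoint, so at least $E_j/9$ events of level $j$ have at most eight marked vertices in their cylinder.

Fix such an event $e=(\omega,[s,t])$ and write $u=u_j$. By validity:

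* a point of the forest with time in $[s,t]$ is at distance at most $0.2u$ or at least $0.8u$ from $a_e$;
* a point with time $s$ is at distance at most $0.1u$ or at least $(\Lambda-0.1)u$ from $a_e$.

Walk from $x_e$ towards its root. The distance to $a_e$ starts in $[0.9u,1.1u]$. By continuity it stays at least $0.8u$ until the walk first reaches time $s$. At that moment it is therefore at least $(\Lambda-0.1)u$.

For $b=1,\dots,10$, let $z_b$ be the first point of the walk at distance $3^bu$ from $a_e$. The walk up to $z_{10}$ lies in $Z_e$, at times strictly greater than $s$. One of the nine arcs from $z_b$ to $z_{b+1}$ has no marked vertex in its interior. Delete that interior. Reattach $z_b$, whose time we call $\tau$, by the path
$$w_e\to(a_e,\tau)\to z_b .$$
This removes length at least $2\cdot3^bu$ and adds length $3^bu$, so it saves at least $3u$.

Do this for all the selected events. The deleted arcs are disjoint, all terminals remain, and every non-root vertex still has one parent. A cycle would have to use a new path. That is impossible, since time strictly increases along a new path and never decreases along an edge. So the result $F_{j+1}$ is a forest.

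Each new point is within $(3^9+0.1)u\le u_{j+1}/10$ of the particle of its event, so $F_{j+1}$ is $(j+1)$-valid. The total saving is at least $u_jE_j/3$, which proves (2). ∎

We need a version for measures. Let $\Omega$ consist of $kN$ particles of mass $1/N$ each, and let $y^t$ be their mass distribution at time $t$. From now on, $L$ is the *mass-weighted* total length of the trajectories. For $0<\theta\le k$ define
$$\rho^\theta_t(v)=\int_0^\infty\bigl(\theta-y^t(B(v,r))\bigr)^+dr .$$
This is the cost of gathering mass $\theta$ at $v$. We abbreviate $\rho_t^\theta(p_t(\omega))$ to $\rho^\theta_t(\omega)$.

**Lemma 4.** Every interval family satisfies
$$\frac1N\sum_{(\omega,[s,t])}\bigl(\rho^\theta_s(\omega)-\Lambda\rho^\theta_t(\omega)\bigr)^+\le210\,\Lambda e^\theta L .$$
The same holds with $s$ and $t$ exchanged in the summand.

*Proof.* Keep each particle independently with probability $q=1-e^{-1/N}$. Let $\nu$ be the nearest-neighbour distance in the sample, with $\nu=\infty$ for a sole particle.

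Fix $(\omega,[s,t])$ and $r\ge0$. Put $A=y^s(B(p_s(\omega),r))$ and $A'=y^t(B(p_t(\omega),r/\Lambda))$. Given that $\omega$ is kept, $\nu_s(\omega)>r$ has probability $e^{1/N-A}$, and $\Lambda\nu_t(\omega)>r$ has probability $e^{1/N-A'}$. Therefore
$$\Pr[\Lambda\nu_t(\omega)\le r<\nu_s(\omega)\mid\omega\text{ kept}]\ge(e^{-A}-e^{-A'})^+\ge e^{-\theta}\bigl((\theta-A)^+-(\theta-A')^+\bigr).$$

Integrate over $r$. The pair contributes at least $qe^{-\theta}(\rho^\theta_s(\omega)-\Lambda\rho^\theta_t(\omega))^+$ in expectation to the left side of Theorem 3 for the sample. (That side is read as 0 if fewer than two particles are kept.) The expected right side is $210\Lambda qNL$. This proves the first claim, and reversing time gives the second. ∎

## 3. Consolidation

Call a schedule *$1/N$-integral* if all its entries are multiples of $1/N$.

**Proposition 5.** There is an absolute constant $C_3$ with the following property. Let $y$ be a $1/N$-integral schedule, where $N=2$ or $20\mid N$. In polynomial time one can sample a $1/N$-integral schedule $\bar y$ such that:

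1. $\mathbb E\operatorname{mov}(\bar y)=O(\operatorname{mov}(y))$;
2. $\mathbb E\,\bar y^t(x)\le85\,y^t(x)$ for all $t,x$;
3. in every outcome, if $y^t(B(v,r))\ge0.95$, then $B(v,C_3r)$ contains either two points of $\bar y^t$-mass greater than $1/2$, or one point of $\bar y^t$-mass at least $\min\{1,y^t(B(v,r))\}$.

Choose $1/N$-integral optimal transport plans between consecutive stages and decompose them into paths. This represents $y$ by $kN$ particles with $L=\operatorname{mov}(y)$ and at most $n^2T$ distinct trajectories. We will give each particle a *shadow* $q_t(\omega)\in X$, and $\bar y^t$ will be the mass distribution of the shadows.

Set
$$C_1=14000\Lambda,\qquad C_2=4\Lambda C_1,\qquad K=2^{60}-1,\qquad C_3=(3K+1)(C_2+1).$$
Note that $K\ge164\Lambda C_1+1$. Let $m=0.55$ if $20\mid N$, and $m=1$ if $N=2$. All ties below are broken by a fixed order.

Write $\rho_t=\rho_t^{0.95}$. Directly from the definition, $\rho_t$ is 1-Lipschitz on $X$, and
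$$y^t(B(v,r))\ge0.95\ \Rightarrow\ \rho_t(v)\le r,\qquad\qquad y^t\bigl(B(v,20\rho_t(v))\bigr)\ge0.9.\tag{3}$$

For $a\in X$ and $r\ge0$, a set of particles is *$(a,r)$-tight* at time $t$ if each of its particles satisfies
$$d(p_t(\omega),a)\le160r,\qquad r\le\rho_t(\omega)\le50r .$$
It is *tight* if this holds for some $a$ and $r$.

**Lemma 6.** For all $t$ and $v$ there is a tight set $Q_t(v)$ of mass at least $0.9$. Its particles lie in $B(v,40\rho_t(v))$ and have $\rho_t\le21\rho_t(v)$.

*Proof.* Start at $a=v$. While some $x\in B(a,20\rho_t(a))$ has $\rho_t(x)<\rho_t(a)/2$, replace $a$ by $x$. At the end, let $Q_t(v)$ consist of the particles in $B(a,20\rho_t(a))$.

By (3) they have mass at least $0.9$. Their $\rho_t$-values lie in $[\rho_t(a)/2,\,21\rho_t(a)]$, so the set is $(a,\rho_t(a)/2)$-tight. The radii of the successive balls sum to at most $40\rho_t(v)$. ∎

### 3.1 Hubs

A *hub* $h$ has a fixed center $a_h$, a fixed radius $r_h$, and a set of *members* that can only shrink. A particle that is a member of no hub is *free*. Initially there are no hubs. At each time $t=1,\dots,T$, do the following in order.

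* **H1.** A member $\omega$ leaves its hub $h$ if it has travelled more than $r_h$ since $h$ was created, or if $\rho_t(\omega)<r_h/(2\Lambda)$.
* **H2.** A hub whose members have mass at most $1/2$ *dies*, and its remaining members leave.
* **H3.** While there is an $(a,r)$-tight set of free particles of mass $m$, create a hub with these members, center $a$ and radius $r$.

Statements about time $t$ refer to the state after the updates at that time. Members of $h$ are always within $161r_h$ of $a_h$. Define
$$D(v,h)=d(v,a_h)+161r_h,$$
which bounds the distance from $v$ to every member of $h$. A member $\omega$ of $h$ satisfies
$$D(p_t(\omega),h)\le322r_h\le644\Lambda\rho_t(\omega).\tag{4}$$
By Lemma 6 and (4), every hub $h$ with a member in $Q_t(v)$ satisfies
$$D(v,h)\le(40+21\cdot644\Lambda)\rho_t(v)\le C_1\rho_t(v).\tag{5}$$

Such a hub exists for every $v$. Indeed, after H3 every tight set of free particles has mass less than $m$, whereas $Q_t(v)$ has mass at least $m$. (For $N=2$, mass at least $0.9$ means mass at least 1.)

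### 3.2 Attachments

An isolated hub must also collect the mass around it. For this purpose any particle, free or not, may be *attached* to one hub. An attachment has a fixed scale $R$. Attachments do not affect H1–H3. At time $t$, after H3, do the following in order.

* **A1.** If a hub $h$ has just died, *transfer* its attachments to the living hub $h'$ minimizing $D(a_h,h')$. A transfer does not end an attachment.
* **A2.** End an attachment of $\omega$, with scale $R$ and current hub $h$, if any of the following holds:
  * (i) $D(p_t(\omega),h)>2C_1R$;
  * (ii) $\rho_t(\omega)<R/(2\Lambda)$;
  * (iii) $y^t(B(p_t(\omega),4C_1R))>41$.
* **A3.** For each unattached $\omega$ with $y^t\bigl(B(p_t(\omega),K\rho_t(\omega))\bigr)\le40$, start an attachment of scale $R=\rho_t(\omega)$ to the hub minimizing $D(p_t(\omega),\cdot)$.

By (5), a new attachment has $D(p_t(\omega),h)\le C_1R$. It satisfies none of (i)–(iii). Hence after A3 no attachment satisfies any of (i)–(iii). Together with (4), this gives
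$$D(p_t(\omega),h)\le C_2\rho_t(\omega)\quad\text{if $\omega$ is a member of $h$ or is attached to $h$.}\tag{6}$$

Moreover, *the mass attached to any hub is at most 41*. To see this, take the attached particle with the largest scale $R$. Since (i) fails for every attachment, all particles attached to the hub are within $4C_1R$ of it. Since (iii) fails, they have mass at most 41.

### 3.3 Shadows

So far the construction is deterministic. For each hub $h$, let $U_h$ be its set of members at the last time it is alive. These particles have mass greater than $1/2$ and are members throughout its life. Choose a uniformly random *carrier* from $U_h$. The *location* of $h$ at time $t$ is the position of its carrier. It is within $D(v,h)$ of any point $v$.

Let $\tilde q_t(\omega)$ be the location of the hub to which $\omega$ is attached, or $p_t(\omega)$ if $\omega$ is unattached. The shadow $q_t(\omega)$ is the location of the hub of which $\omega$ is a member, or $\tilde q_t(\omega)$ if $\omega$ is free. By (6),
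$$d(p_t(\omega),q_t(\omega))\le C_2\rho_t(\omega),\qquad d(p_t(\omega),\tilde q_t(\omega))\le C_2\rho_t(\omega).\tag{7}$$

Each hub receives shadows of mass at most 42. It is located at $x$ with probability at most twice the mass of $U_h$ at $x$. The sets $U_h$ of simultaneously living hubs are disjoint. Hence $\mathbb E\,\bar y^t(x)\le(1+84)\,y^t(x)$, which is property 2.

### 3.4 Proof of property 3

Fix $t$ and omit it from the notation. Suppose $y(B(v,r))\ge0.95$, so that $\rho(v)\le r$. Call a hub *near* if $D(v,h)\le C_3r$. By (5), a near hub exists.

If $N=2$, its members have mass 1, and we are done. If there are two near hubs, each places mass greater than $1/2$ at its location. We are then done whether or not the two locations coincide. So assume that $m=0.55$ and that $h$ is the only near hub.

Let $G$ be the set of particles in $B(v,3Kr)$. They have $\rho\le(3K+1)r$. By (5), (6) and the choice of $C_3$, for each $\omega\in G$:

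* $\omega$ can be a member only of $h$, and can be attached only to $h$;
* every non-free particle of $Q(p(\omega))$ is a member of $h$.

The free part of $Q(p(\omega))$ has mass less than $0.55$. So $Q(p(\omega))$ contains members of $h$ of mass greater than $0.35$. The members of $h$ have total mass at most $0.55$, so any two of these sets intersect. By Lemma 6,
$$d(p(\omega),p(\omega'))\le40\bigl(\rho(\omega)+\rho(\omega')\bigr)\qquad(\omega,\omega'\in G).\tag{8}$$
Thus, for every $s\ge0$, the particles of $G$ with $\rho\in[s,2s]$ form a tight set, centered at any one of them. Consequently,
$$\text{the free particles of $G$ with $\rho\in[s,2s]$ have mass less than }0.55.\tag{9}$$

Let $s_1$ be the least $s$ such that $\{\omega\in G:\rho(\omega)\le s\}$ has mass at least 1, with $s_1=\infty$ if there is no such $s$. Put
$$s_*=\min(s_1,2r),\qquad Y=\{\omega\in G:\rho(\omega)\le s_*\}.$$
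Particles in $B(v,r)$ have $\rho\le2r$. So $Y$ has mass at least $\min\{1,y(B(v,r))\}$.

Let $\omega\in Y$. Applying (8) to $\omega$ and a particle in $B(v,r)$ gives $d(v,p(\omega))\le161r$. Hence all particles in $B(p(\omega),K\rho(\omega))$ belong to $G$. They have $\rho\le(K+1)s_*=2^{60}s_*$. We bound their mass in three parts:

* those with $\rho<s_*$ have mass less than 1;
* the members of $h$ have mass at most $0.55$;
* the rest have mass at most $60\cdot0.55$, by (9).

The total is less than 40. By A3, $\omega$ is attached, necessarily to $h$. So every particle of $Y$ has its shadow at the location of $h$. This proves property 3. ∎

### 3.5 Movement

Call a time $t$ *exceptional* if some hub or attachment created at time $t$ still exists at time $T$.

**Lemma 7.** The sum of $\mathbb E\,W(\bar y^{t-1},\bar y^t)$ over the non-exceptional times $t\ge2$ is $O(L)$.

*Proof.* Let $\sigma_t=\rho_t^{41}$ if $k>41$. Otherwise (iii) never holds, and we put $\sigma_t=0$.

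Give a membership or attachment of $\omega$ that starts at $s$ and ends at $t$ the *budget*
$$\beta=\operatorname{len}(\omega,[s,t])+(\rho_s(\omega)-\Lambda\rho_t(\omega))^++(\rho_t(\omega)-\Lambda\rho_s(\omega))^++(\sigma_s(\omega)-\Lambda\sigma_t(\omega))^+,$$
where $\operatorname{len}$ is the distance travelled. The ended memberships form an interval family, and so do the ended attachments. By Lemma 4,
$$\frac1N\sum\beta=O(L).$$

**Memberships.** A membership that ends by H1 has $r_h\le2\beta$, since $\rho_s(\omega)\ge r_h$. A hub that dies has lost mass at least $0.05$ through H1. Hence
$$\sum_{h\text{ dies}}r_h=O(L).$$
The memberships ended by H2 have mass at most $1/2$ per dead hub. It follows that $\frac1N\sum r_h=O(L)$, where the sum is over all ended memberships.

By tightness at creation, a membership ending at $t$ has $\rho_t(\omega)\le50\Lambda r_h+\beta$ and $d(p_t(\omega),a_h)\le160r_h+\beta$. Therefore
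$$\frac1N\sum_{\text{ended memberships}}\bigl(r_h+\rho_t(\omega)+d(p_t(\omega),a_h)\bigr)=O(L).\tag{10}$$

**Transfers.** Suppose $h$ dies at time $t$, and let $h'$ be as in A1. Put $J_h=161r_h+D(a_h,h')$. By (5),
$$J_h\le161r_h+C_1\rho_t(a_h).$$
Memberships in $h$ of mass greater than $1/2$ end at time $t$. Each of them satisfies $\rho_t(a_h)\le\rho_t(\omega)+d(p_t(\omega),a_h)$. Averaging over them and using (10) gives
$$\sum_{h\text{ dies}}J_h=O(L).\tag{11}$$
The transfer affects mass at most 41. The location of $h$ at time $t-1$ is within $J_h$ of the location of $h'$ at time $t$. Also, $D(x,h')\le D(x,h)+J_h$ for every $x$.

**Attachments.** Consider an ended attachment of scale $R$.

* If it ends by (i), then $D$ has grown by more than $C_1R$. So $C_1R\le\beta+\sum J_h$, where the sum is over its transfers.
* If it ends by (ii), then $R\le2\beta$.
* If it ends by (iii), then $\sigma_t(\omega)\le164C_1R$, while A3 gives $\sigma_s(\omega)\ge KR$. So $R\le\beta$.

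Together with (11), this gives
$$\frac1N\sum_{\text{ended attachments}}R=O(L).\tag{12}$$

**Carriers.** The expected distance travelled by the carrier of $h$ during the life of $h$ is at most twice the mass-weighted distance travelled by $U_h$ in that period. These expectations sum to at most $2L$. Each hub carries mass at most 42, so following carriers costs $O(L)$ in expectation.

**Movement of $\tilde q$.** Let $t$ be non-exceptional. If no attachment of $\omega$ starts or ends at $t$, then $\tilde q(\omega)$ follows $\omega$, follows a carrier, or makes a transfer. These costs are already bounded. Otherwise,
$$d(\tilde q_{t-1}(\omega),\tilde q_t(\omega))\le2C_1R_{\rm old}+d(p_{t-1}(\omega),p_t(\omega))+C_1R_{\rm new}.$$
Here $R_{\rm old}$ and $R_{\rm new}$ are the scales of the attachments ending and starting at $t$, taken as 0 if absent. Since $t$ is not exceptional, the new attachment eventually ends, so (12) covers both scales. Thus the expected mass-weighted movement of $\tilde q$ at non-exceptional times is $O(L)$.

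**Movement of $q$.** At a non-exceptional time $t$ there are four cases.

* The particle is free at both $t-1$ and $t$. Then $q$ moves as $\tilde q$ does.
* It is a member of the same hub at both times. Then $q$ follows the carrier.
* Its membership in $h$ ends at $t$. By (7), $q$ moves at most $161r_h+d(a_h,p_t(\omega))+C_2\rho_t(\omega)$, which (10) covers.
* It is free at $t-1$ and joins a new hub $h$ at $t$. By (7) and tightness, $q$ moves at most $d(\tilde q_{t-1}(\omega),\tilde q_t(\omega))+100C_2r_h$. The hub eventually dies, so this membership ends and (10) covers the last term.

The shadows define a transport plan from $\bar y^{t-1}$ to $\bar y^t$, so the lemma follows. ∎

### 3.6 Removing the exceptional times

Let $H=2k+n^2T$. Form a longer schedule in which every particle runs through its trajectory forwards and then backwards, $2H$ times over. Its mass-weighted length is $4HL$. Run the whole construction on this longer schedule.

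Fewer than $2k$ hubs are alive at the end. Particles with the same trajectory have the same attachment history, because A1–A3 do not refer to a particle's membership. Each particle has at most one attachment at the end. So there are at most $H$ exceptional times, and they do not depend on the carriers.

At least $H$ of the $2H$ forward passes therefore contain no step $t-1\to t$ with $t$ exceptional. Output the shadows on a uniformly random such pass. By Lemma 7 its expected movement is $O(4HL)/H=O(L)$, which is property 1. Properties 2 and 3 hold at every time of the longer schedule, and so they hold on the chosen pass.

**Running time.** The number $N$ may be exponential, so we store indistinguishable particles as a class with a multiplicity. Initially there are at most $n^2T$ classes. Creating a hub needs to split at most one class, and fewer than $2k$ hubs are created at each time.

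An $(a,r)$-tight set remains tight if $r$ is raised to the smallest $\rho_t$-value in the set. So H3 only needs to try the $n^2$ pairs $(a,\rho_t(x))$ with $a,x\in X$. The construction is therefore polynomial in $k$, $\log N$ and the input size. This completes the proof of Proposition 5. ∎

## 4. Proof of Theorem 1

We use the following standard consequence of flow integrality.

**Lemma 8.** For a rational schedule $y$ and $\lambda\in\{1,2\}$, one can sample in polynomial time a schedule $z$ with $\mathbb E z=y$, with $\mathbb E\operatorname{mov}(z)\le\operatorname{mov}(y)$, and with
$$\lambda z^t(x)\in\{\lfloor\lambda y^t(x)\rfloor,\lceil\lambda y^t(x)\rceil\}\quad\text{for all }t,x.$$

*Proof.* Build a layered network with one arc for each pair $(t,x)$. Give this arc lower bound $\lfloor\lambda y^t(x)\rfloor$ and upper bound $\lceil\lambda y^t(x)\rceil$. Join its head to the tail of each arc $(t+1,x')$ at cost $d(x,x')$, and add a source and a sink.

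Optimal transport plans for $y$, scaled by $\lambda$, give a feasible flow of value $\lambda k$ and cost $\lambda\operatorname{mov}(y)$. The polytope of feasible flows of this value is integral. Our flow can be written as a convex combination of its vertices in polynomial time [13]. Sample a vertex and divide by $\lambda$. ∎

Choose $N$ divisible by 20 such that $y$ is $1/N$-integral. Apply four steps:
$$y\ \xrightarrow{\text{Prop. 5}}\ \bar y\ \xrightarrow{\text{Lemma 8},\ \lambda=2}\ z\ \xrightarrow{\text{Prop. 5},\ N=2}\ \bar z\ \xrightarrow{\text{Lemma 8},\ \lambda=1}\ S .$$
Conditionally on its input, each step increases the expected movement and each expected coordinate by at most a constant factor. This proves (a) and (b) for large enough $C$.

For (c), put $\delta=(1-y^t(B(v,r)))^+$. If $\delta>0.05$ there is nothing to prove. Otherwise Proposition 5 gives one of two cases in $B(v,C_3r)$.

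* Two points have $\bar y^t$-mass greater than $1/2$. Then both have $z^t$-mass at least $1/2$.
* One point has $\bar y^t$-mass at least $1-\delta$. Then its $z^t$-mass is at least 1, except with probability at most $2\delta$.

So $z^t(B(v,C_3r))\ge1$ with probability at least $1-2\delta$. When this holds, the second application of Proposition 5 gives a point of $B(v,C_3^2r)$ with $\bar z^t$-mass greater than $1/2$. Since $\bar z$ is half-integral, that mass is at least 1, and $S^t$ has a server there. Taking $C\ge C_3^2$ proves (c). ∎

**Prescribed start.** Suppose an integral configuration $S^0$ is prescribed, and include $W(S^0,y^1)$ in $\operatorname{mov}(y)$. If $\operatorname{mov}(y)=0$, then $y$ is already integral.

Otherwise, for each server of $S^0$ add a new pendant point at distance $\operatorname{mov}(y)/k$ from it. Start the schedule with one unit on each new point. This doubles the movement. By (c) with $r=0$, the rounded schedule starts on exactly these points, and by (b) it never uses them again. Replacing its first configuration by $S^0$ only reduces its movement.

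## 5. Proof of Theorem 2

Let $\varphi:[0,\infty)\to[0,\infty)$ be nondecreasing with $\varphi(0)=0$. In the natural LP, a client at $v$ pays
$$c_\varphi(v,y^t)=\min\Bigl\{\sum_x\varphi(d(v,x))\,\xi(x):\ 0\le\xi\le y^t,\ \sum_x\xi(x)=1\Bigr\}.$$
The minimum uses the nearest unit of mass. It therefore equals $\mathbb E\,\varphi(Z)$, where $\Pr[Z>r]=(1-y^t(B(v,r)))^+$. Integrating the tail bound (c) gives
$$\mathbb E\,\varphi\bigl(d(v,S^t)/C\bigr)\le20\,c_\varphi(v,y^t).\tag{13}$$

**Part 1.** Consider the objective
$$\gamma\operatorname{mov}(S)+\sum_{t,x}f_t(x)S^t(x)+\sum_{t,v}\varphi_{t,v}\bigl(d(v,S^t)\bigr).$$
Here $f_t\ge0$ are opening costs, and each $\varphi_{t,v}$ is as above and satisfies $\varphi_{t,v}(cr)\le c^p\varphi_{t,v}(r)$ for all $c\ge1$, for a fixed $p\ge1$. This includes weighted $k$-median, weighted $k$-means, and the prize-collecting costs $\min(wr^p,\text{penalty})$.

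Replace $S$ by a fractional schedule $y$ and each service cost by $c_{\varphi_{t,v}}(v,y^t)$. Set $y^t(x)=0$ at forbidden locations. This is a polynomial-size LP relaxation. Solve it and apply Theorem 1. By (b), no forbidden location is used. By (a), (b) and (13), the expected cost is $O(C^p)$ times the LP value.

**Part 2.** We recall the reduction of [8]. Given an integral schedule $S$, move to $S^t$ before request $t$ and serve the request by a round trip. This online policy has expected cost at most
$$\operatorname{mov}(S)+2\sum_{t,v}\pi_t(v)\,d(v,S^t).\tag{14}$$

Let $A_t$ be the configuration of an optimal policy after request $t$, and let $\mathrm{OPT}$ be its expected cost. Since $A_{t-1}$ is independent of request $t$,
$$\mathbb E\sum_v\pi_t(v)\,d(v,A_{t-1})\le\mathbb E\,W(A_{t-1},A_t).$$
So the random schedule $S^t=A_{t-1}$ has expected value at most $3\,\mathrm{OPT}$ in (14). Hence the minimum of (14) is at most $3\,\mathrm{OPT}$, and Part 1 approximates this minimum within a constant.

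**Part 3.** Each stage has a set of allowed locations, a set of $\ell\le n$ clients, and weights $w_1\ge\dots\ge w_\ell\ge w_{\ell+1}=0$. Its service cost is $\operatorname{ord}(x)=\sum_iw_ix_i^\downarrow$, where $x^\downarrow$ lists the client distances in decreasing order. We use the threshold-guessing method of [4].

Let $o_1\ge\dots\ge o_\ell$ be the distances at this stage in an optimal solution. For $i$ a power of two, let $\tau_i$ be the least number of the form $o_12^{-j}$, with $0\le j\le\lceil\log_2\ell\rceil$, that is at least $o_i$. For other $i$, let $\tau_i$ equal the value at the preceding power of two.

The sequence $\tau$ is nonincreasing. It is determined by $o_1$ and a monotone sequence of $O(\log n)$ integers of size $O(\log n)$. So we can enumerate all candidates, for all stages together, in time $n^{O(T)}$. For the correct candidate, $o_i\le\tau_i\le2o_{\lceil i/2\rceil}+o_1/\ell$. Hence $\sum_iw_i\tau_i\le5\operatorname{ord}(o)$.

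Put
$$A=\sum_i(w_i-w_{i+1})\,i\tau_i,\qquad\varphi(r)=\sum_i(w_i-w_{i+1})(r-\tau_i)^+.$$
The $i$ largest entries of any vector $x$ sum to at most $i\tau_i+\sum_j(x_j-\tau_i)^+$. For $x=o$, this expression is at most $\sum_{j\le i}\tau_j$. Therefore
$$\operatorname{ord}(x)\le A+\sum_j\varphi(x_j)\quad\text{for all }x,\qquad A+\sum_j\varphi(o_j)\le5\operatorname{ord}(o).$$

Solve the LP with these service functions and round it. Apply the first inequality to the client distances divided by $C$, and then use (13) and (a). By the second inequality, the expected total cost for the correct guess is at most $100C$ times the optimum. Return the best solution over all guesses. ∎

## 6. Limits of the result

Removing the restriction to fixed $T$ in Part 3 would require progress on a different problem. Take a uniform metric, the maximum-distance objective and a prohibitive movement price. The task is then to leave $n-k$ points unoccupied while meeting as few client sets as possible. This is Minimum $p$-Union, for which only polynomial approximation ratios are known.

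Our rounding uses the entire fractional schedule. That suffices for multistage problems and for independent stochastic requests. We do not obtain constant-loss *online* rounding, and we do not settle the question of Coester and Tudose [15] on $k$-server with Markov requests.

## References

1. S. Ahmadian, Z. Friggstad, C. Swamy. Local-search based approximation algorithms for mobile facility location problems. arXiv:1301.4478.
2. H.-C. An, A. Norouzi-Fard, O. Svensson. Dynamic facility location via exponential clocks. *ACM Trans. Algorithms* 13(2), 2017.
3. E. Bampis, B. Escoffier, A. Kononov. LP-based algorithms for multistage minimization problems. arXiv:1909.10354.
4. D. Chakrabarty, C. Swamy. Approximation algorithms for minimum norm and ordered optimization problems. STOC 2019.
5. M. Charikar, S. Guha, É. Tardos, D. Shmoys. A constant-factor approximation algorithm for the $k$-median problem. STOC 1999.
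6. D. Christou. The competitive ratio of stochastic $k$-server. arXiv:2612.11992.
7. C. Coester, Y. Huang, M. Mitzenmacher. Competitive online clustering with movement cost. arXiv:2610.22824.
8. S. Dehghani, S. Ehsani, M. Hajiaghayi, V. Liaghat, S. Seddighin. Stochastic $k$-server: How should Uber work? arXiv:1705.05755.
9. S. Deng, J. Li, Y. Rabani. Approximation algorithms for clustering with dynamic points. arXiv:2006.14403.
10. D. Eisenstat, C. Mathieu, N. Schabanel. Facility location in evolving metrics. ICALP 2014.
11. D. Fotakis, L. Kavouras, P. Kostopanagiotis, P. Lazos, S. Skoulakis, N. Zarifis. Reallocating multiple facilities on the line. arXiv:1905.12379.
12. Z. Friggstad, M. Salavatipour. Minimizing movement in mobile facility location problems. *ACM Trans. Algorithms* 7(3), 2011.
13. M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
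14. A. Gupta, K. Talwar, U. Wieder. Changing bases: Multistage optimization for matroids and matchings. ICALP 2014.
15. C. Coester, A. Tudose. Markov metrical task systems. arXiv:2611.37867.
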